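\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[A spectral gap for non-arithmetic Fuchsian groups]{An explicit spectral gap for congruence covers of non-arithmetic Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a cofinite Fuchsian group with a modular embedding $z\mapsto(z,f_2(z),\dots,f_d(z))$, and let $\kappa$ be the mean value of $\sum_j\|f_j'\|^2$ on $\Lambda\backslash\HH$. Such a group has congruence subgroups $\Lambda(q)$, although in general it is not arithmetic. For $\kappa<975/1024$ we prove an analogue of Selberg's $3/16$ theorem: there is an explicit interval in which all Laplace eigenvalues of all the surfaces $\Lambda(q)\backslash\HH$ come from one fixed level.

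For the Hecke group $G_5$, and for each of its subgroups of finite index, the interval can be taken to be $[0,0.0468]$. Moreover $\lambda_1(G_5(q)\backslash\HH)\geq 1/60$ whenever $q$ has no prime factor below $10^6$. For the same $q$, the new eigenvalues of the level $q$ covers of all primitive Teichm\"uller curves in the stratum $\mathcal H(2)$ are bounded below by one absolute positive constant.
\end{abstract}

\maketitle

\section*{Introduction}

Let $B$ be a quaternion algebra over a totally real number field $F$, split at exactly $d\geq2$ real places. Let $\OO$ be a $\ZZ$-order in $B$, and let $\Gamma$ be its group of elements of reduced norm one. The split places give an embedding $\gamma\mapsto(\gamma_1,\dots,\gamma_d)$ of $\Gamma$ as an irreducible lattice in $\SL(2,\RR)^d$. Put $X=\Gamma\backslash\HH^d$, where $\HH$ is the hyperbolic plane.

Let $\Lambda$ be a subgroup of $\Gamma$, containing $-1$, whose first projection is a cofinite Fuchsian group, and put $M=\Lambda\backslash\HH$. We assume that $\Lambda$ has a \emph{modular embedding}. This means that there are maps $f_2,\dots,f_d:\HH\to\HH$, each holomorphic or antiholomorphic, such that
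$$f_j(\gamma_1z)=\gamma_jf_j(z)\qquad(\gamma\in\Lambda).$$
Up to finite index, all non-arithmetic triangle groups \cite{CW} and all non-arithmetic Veech lattices \cite{Mc1,Mo} arise in this way. For an integer $q\geq1$ and a subgroup $\Lambda'\subset\Gamma$, set
$$\Lambda'(q)=\{\gamma\in\Lambda' \mid \gamma-1\in q\OO\}.$$
The \emph{new} eigenvalues of $\Lambda(q)\backslash\HH$ are the eigenvalues of the Laplacian on the orthogonal complement of the functions lifted from $M$.

Selberg \cite{Se} showed that $\lambda_1\geq3/16$ for every congruence subgroup of $\SL(2,\ZZ)$. A non-arithmetic group $\Lambda$ has infinite index in $\Gamma$, and the eigenfunctions on its congruence covers are not automorphic forms on an adelic group. These covers are known to have a spectral gap by methods of additive combinatorics. To our knowledge, no numerical value of that gap has been given for any non-arithmetic cofinite Fuchsian group. Here we obtain such values, with explicit dependence on the group and on the level.

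\subsection*{Main result}
Table~\ref{tabInv} lists the quantities on which our bound depends. By the Schwarz--Pick lemma, $0\leq P\leq d-1$.

\begin{table}[ht]
\caption{Invariants of the modular embedding}\label{tabInv}
\begin{tabular}{|c|l|}
\hline
Symbol & Meaning\\
\hline\hline
$d$ & number of real places at which $B$ splits\\
\hline
$P(z)$ & $\sum_{j=2}^d\|f_j'(z)\|^2$, with norms taken in the hyperbolic metric\\
\hline
$\kappa$ & mean value of $P$ on $M$\\
\hline
$\nu$ & the smaller of $1/4$ and the bottom of the non-zero spectrum of $M$\\
\hline
$v$ & $|M|/|X|$, the area of $M$ divided by the volume of $X$\\
\hline
\end{tabular}
\end{table}

The fully explicit bound is Theorem~\ref{thmExplicit}. It has the following consequence (Theorem~\ref{thmMain}).

\begin{thm*}
Suppose that $\kappa<975/1024$, and let
$$\beta=\frac{\nu}{d^2}\left(\frac{975}{1024}-\kappa\right)^2.$$
If $d=2$ and $\nu=1/4$, one may instead let
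$$\beta=\frac18\left(\frac{975}{1024}-\sqrt\kappa\right).$$
Let $\Lambda'$ have finite index in $\Lambda$, and let $\beta'<\beta$. Then there is an integer $q_0$ such that, for every $q$, each $L^2$ eigenfunction on $\Lambda'(q)\backslash\HH$ with eigenvalue at most $\beta'$ is invariant under $\Lambda'(q_0)$.
\end{thm*}

The first examples are the Hecke groups. For $m\geq3$ let $\xi=2\cos(\pi/m)$, and let
$$G_m=\left\langle\begin{pmatrix}0&-1\\1&0\end{pmatrix},\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\right\rangle,\qquad
\Lambda_m=\left\langle-1,\begin{pmatrix}1&1\\0&1\end{pmatrix},\begin{pmatrix}1&0\\ \xi^2&1\end{pmatrix}\right\rangle.$$
The group $\Lambda_m$ is conjugate to $G_m$ for odd $m$, and to a subgroup of index two for even $m$. It is non-arithmetic unless $m=3,4,6$. Table~\ref{tabHecke} gives the resulting values of $\beta$.

\begin{table}[ht]
\caption{The spectral gap for $\Lambda_m$}\label{tabHecke}
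\begin{tabular}{|c||c|c|c|c|c|c|c|}
\hline
$m$ & 5 & 7 & 8 & 9 & 10 & 12 & 18\\
\hline\hline
$d$ & 2 & 3 & 2 & 3 & 2 & 2 & 3\\
\hline
$\kappa$ & $1/3$ & $4/5$ & $1/3$ & $6/7$ & $1/2$ & $1/5$ & $3/4$\\
\hline
$\beta>$ & 0.0468 & 0.00064 & 0.0468 & 0.00025 & 0.0306 & 0.0631 & 0.0011\\
\hline
\end{tabular}
\end{table}

For $m=5$ we also make the range of levels numerical (Theorem~\ref{thmGolden}).

\begin{thm*}
Let $q$ have no prime factor below $10^6$. Then the non-zero spectrum of $G_5(q)\backslash\HH$ lies in $[1/60,\infty)$.
\end{thm*}

The discriminant of $F$ enters our estimates only through $v$. This allows us to treat an infinite family of commensurability classes at once (Theorem~\ref{thmTeich}). Recall that $\mathcal H(2)$ is the stratum of holomorphic one-forms with a double zero on curves of genus two.

\begin{thm*}
There is an absolute constant $c>0$ with the following property. Let $\Lambda\backslash\HH$ be any primitive Teichm\"uller curve in $\mathcal H(2)$, and let $q$ have no prime factor below $10^6$. Then every new eigenvalue of $\Lambda(q)\backslash\HH$ is at least $c$.
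\end{thm*}

\subsection*{Connection to existing literature}
For congruence subgroups of $\SL(2,\ZZ)$, Kim and Sarnak \cite{KS} improved Selberg's bound to $975/4096$. Blomer and Brumley \cite{BB} extended this to all number fields. Their theorem is the only estimate from automorphic forms that we use.

Sarnak and Xue \cite{SX} obtained the bound $5/36$ for new eigenvalues of compact arithmetic surfaces by comparing multiplicities with a lattice point count. Gamburd \cite{Ga} carried their method over to subgroups of $\SL(2,\ZZ)$ with critical exponent above $5/6$. Calder\'on and Magee \cite{CM} reached $4/5$ for Schottky groups, Magee \cite{Ma1} treated higher dimensions, and Soares \cite{So} has results for almost all primes under the generalized Riemann hypothesis. In all of these works the group lies in an arithmetic lattice acting on the same hyperbolic space. This excludes non-arithmetic lattices.

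The method of Bourgain and Gamburd \cite{BG} has no such restriction. It was extended to number fields and square-free levels by Varj\'u \cite{Va}, and to arbitrary levels by He and de Saxc\'e \cite{HS}. With Brooks's comparison of graphs and surfaces \cite{Br2}, it gives each of our non-arithmetic groups an unspecified gap depending on that group. Kowalski \cite{Ko} computed the constants of this method for subgroups of $\SL(2,\ZZ)$. In his main example the gap is $2^{-2^{36}}$, for primes $p\geq2^{2^{46}}$. For congruence covers of a whole stratum of one-forms, as opposed to a Teichm\"uller curve in it, a uniform gap is due to Magee \cite{Ma2}.

Several ideas in our proof are borrowed. The use of the large degrees of congruence representations goes back to \cite{SX}. Shalom \cite{Sh} showed that expansion can pass from a lattice to suitable subgroups of infinite index. Pushing a function down a covering by taking the square root of a sum of squares is a device of Brooks \cite{Br1}. Replacing vectors by positive Hilbert--Schmidt operators is familiar from Bekka's theory of amenable representations \cite{Be}.

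\subsection*{Outline}
An eigenfunction on a congruence cover of $M$ gives a section $\phi$ of a flat unitary bundle. We replace $\phi$ by the positive operator $(\phi\phi^*)^{1/2}$, spread it over a tube around the graph of $(f_2,\dots,f_d)$, and push the result down to $X$. Because of positivity, the overlapping sheets of the tube do not cancel. Because the rank is small, the result is far from constant. The spectral gap of $X$ then bounds the energy of $\phi$ from below, up to the cost of the tube, which is measured by $P$.

Section~\ref{secPrelim} collects the preliminary lemmas, and \S\ref{secEnergy} carries out the construction. The general bound is deduced in \S\ref{secBound}. It is applied to Hecke groups in \S\ref{secHecke} and to Teichm\"uller curves in \S\ref{secTeich}.

\subsection*{Concluding remarks}
The method does not reach all groups with a modular embedding. For example, it gives nothing for $G_{11}$ or $G_{14}$, where $\kappa=16/9$ and $\kappa=1$. Under Selberg's eigenvalue conjecture for $\Gamma$, the same proof works with $1$ in place of $975/1024$.

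The constant $c$ in the last theorem comes from a compactness argument, and we have not computed it. Also, that theorem concerns new eigenvalues only, and makes no claim about the spectrum of the Teichm\"uller curves themselves.

\section{Preliminary lemmas}\label{secPrelim}

\subsection{Notation}
All representations are unitary and finite dimensional. A \emph{congruence representation} of $\Gamma$ is one that is trivial on some $\Gamma(q)$. For a linear map $S$ between Hilbert spaces, $|S|=(\tr SS^*)^{1/2}$ is its Hilbert--Schmidt norm, and
$$[S]=(SS^*)^{1/2}.$$
The operator $[S]$ is positive semi-definite, with the same norm and rank as $S$.

A \emph{test section} on a quotient of $\HH$ or $\HH^d$ is a locally Lipschitz equivariant function with compact support in the quotient. Its $L^2$ norm over the quotient is written $\|\cdot\|$. For test sections on quotients of $\HH$ and $\HH^d$ respectively, put
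$$\E(\phi)=\int|\nabla\phi|^2,\qquad \E_1(\Psi)=\int|\nabla_1\Psi|^2,$$
where $\nabla_1$ is the gradient in the first variable.

Let $(\rho,V)$ be a representation of $\Gamma$, and let $(\tau,W)$ be a representation of $\Lambda$. We denote by $\lambda(\rho,\tau)$ the infimum of $\E(\phi)$ over test sections $\phi:\HH\to\Hom(W,V)$ such that
\begin{equation}\label{eqSection}
\|\phi\|=1,\qquad \phi(\gamma_1z)=\rho(\gamma)\phi(z)\tau(\gamma)^{-1}\quad(\gamma\in\Lambda).
\end{equation}

\subsection{Matrix inequalities}
We quote two results. The inequality of Araki and Yamagami \cite{AY} states that
\begin{equation}\label{eqAY}
\big|[S]-[T]\big|^2\leq2|S-T|^2.
\end{equation}
It extends from square to rectangular matrices by adding zero rows or columns. A case of Lieb's concavity theorem \cite{Li} states that $(S,T)\mapsto\tr(S^{1/2}T^{1/2})$ is jointly concave on pairs of positive semi-definite matrices.

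\begin{lem}\label{lemAbs}
For $S,T\in\Hom(W,V)$,
$$\big|[S]-[T]\big|^2\leq2|S-T|^2-(|S|-|T|)^2.$$
\end{lem}

\begin{proof}
Let $s=|S|$ and $t=|T|$. If $st=0$, there is equality. Otherwise
$$|S-T|^2=(s-t)^2+st\,|S/s-T/t|^2,$$
and the same identity holds with $[S],[T]$ in place of $S,T$. Now apply \eqref{eqAY} to $S/s$ and $T/t$.
\end{proof}

\begin{lem}\label{lemSum}
Let $S_i,T_i$ be finitely many positive semi-definite operators on $V$. Put $S=(\sum S_i^2)^{1/2}$ and $T=(\sum T_i^2)^{1/2}$. Then
\begin{enumerate}
\item $|S|^2=\sum|S_i|^2$;
\item $|S-T|^2\leq\sum|S_i-T_i|^2$;
\item $\tr S\leq\sum\tr S_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate. Lieb's function is concave and homogeneous of degree one, hence superadditive. Therefore $\tr(ST)\geq\sum\tr(S_iT_i)$, and (2) follows from (1) on expanding the squares. Finally, $\tr S$ is the trace norm of the block row $(S_1\ S_2\ \cdots)$, so (3) is the triangle inequality for that norm.
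\end{proof}

\subsection{An explicit radial function}
For $L>0$ put
$$a_L=\frac14+\frac{\pi^2}{L^2},\qquad b_L=\frac{32\pi^3e^L}{L^3}.$$

\begin{lem}\label{lemRadial}
There is a Lipschitz function $\eta\geq0$ with compact support in $(0,\infty)$ such that, with $dA=2\pi\sinh t\,dt$,
$$\int\eta^2\,dA=1,\qquad\int(\eta')^2\,dA\leq a_L,\qquad\left(\int\eta\,dA\right)^2\leq b_L.$$
\end{lem}

\begin{proof}
Let $g(t)=\sin(\pi t/L)$. Let $\eta_0(t)=g(t)(\pi L\sinh t)^{-1/2}$ for $0<t<L$, and let $\eta_0=0$ elsewhere. Then $\int\eta_0^2\,dA=1$. An integration by parts gives
\begin{align*}
\int(\eta_0')^2\,dA&=\frac2L\int_0^L\left(g'-\tfrac12g\coth t\right)^2dt\\
&=\frac2L\int_0^L\left((g')^2+\frac{g^2}{4}-\frac{g^2}{4\sinh^2t}\right)dt<a_L.
\end{align*}
Since $g(t)\leq\pi(L-t)/L$ and $\sinh t<e^t/2$,
$$\int\eta_0\,dA<\sqrt{\frac{2\pi}{L}}\,\frac\pi L\int_0^L(L-t)e^{t/2}\,dt<\sqrt{\frac{2\pi}{L}}\,\frac{4\pi}{L}e^{L/2}=\sqrt{b_L}.$$
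Both inequalities are strict, and $\eta_0(t)\to0$ as $t\to0$. So we may take for $\eta$ the normalization of $\max(\eta_0-\epsilon,0)$ with $\epsilon>0$ small.
\end{proof}

\subsection{Degrees of congruence representations}

\begin{lem}\label{lemFinite}
For every $n_0$ there is a $q_0$ such that all congruence representations of $\Gamma$ of degree at most $n_0$ are trivial on $\Gamma(q_0)$.
\end{lem}

\begin{proof}
By Jordan's theorem, the image of such a representation has an abelian subgroup of index at most $J=J(n_0)$. As $\Gamma$ is finitely generated, the intersection $N$ of its subgroups of index at most $J$ is normal of finite index. All the representations in question are trivial on $[N,N]$, which has finite index by Margulis's normal subgroup theorem \cite[Chapter IV]{Mar}. Hence there are finitely many of them up to isomorphism. Let $q_0$ be a common multiple of their levels.
\end{proof}

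\begin{lem}\label{lemDegree}
Let $R$ be an order in a number field, and let $\Gamma=\SL(2,R)$. If every prime factor of $q$ is at least $p$, then each non-trivial representation $\rho$ of $\Gamma/\Gamma(q)$ has degree at least $(p-1)/2$.
\end{lem}

\begin{proof}
The ring $R/qR$ is finite, so $\SL(2,R/qR)$ is generated by elementary matrices. In particular it equals $\Gamma/\Gamma(q)$, and there is an elementary matrix $g$ such that $\rho(g)$ has an eigenvalue $\zeta\neq1$. We have $\zeta^q=1$. For $a\in(\ZZ/q\ZZ)^\times$, the matrices $g$ and $g^{a^2}$ are conjugate by a diagonal matrix. Thus all the numbers $\zeta^{a^2}$ are eigenvalues of $\rho(g)$, and at least $(p-1)/2$ of them are distinct.
\end{proof}

\subsection{The spectral gap for $\Gamma$}
Put
$$\lambda_*=\frac14-\left(\frac7{64}\right)^2=\frac{975}{4096}.$$

\begin{thm}[Blomer--Brumley]\label{thmBB}
Let $h$ be a compactly supported Lipschitz function on $\Gamma(q)\backslash\HH^d$, with mean value $\overline h$. Then
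$$\E_1(h)\geq\lambda_*\|h-\overline h\|^2.$$
\end{thm}

This is the classical form of \cite[Theorem 1]{BB}, which bounds by $7/64$ the real parts of the local parameters, at every place, of a unitary cuspidal representation of $\GL(2)$ over a number field. The Jacquet--Langlands correspondence transfers that bound to $B$. When $B$ is a matrix algebra, the continuous spectrum is tempered, and the residual spectrum consists of the constants.

\section{The energy inequality}\label{secEnergy}

Throughout this section, $(\rho,V)$ is an irreducible congruence representation of $\Gamma$ of degree $n$.

\subsection*{Positive sections}

\begin{lem}\label{lemPush}
Let $\Psi:\HH^d\to\End(V)$ be a test section on $\Lambda\backslash\HH^d$, satisfying $\Psi(\gamma z)=\rho(\gamma)\Psi(z)\rho(\gamma)^{-1}$ for $\gamma\in\Lambda$. Suppose that every $\Psi(z)$ is positive semi-definite. Then
$$\E_1(\Psi)\geq\lambda_*\left(\|\Psi\|^2-\frac{1}{n|X|}\Big(\int_{\Lambda\backslash\HH^d}\tr\Psi\Big)^2\right).$$
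\end{lem}

\begin{proof}
For $\gamma\in\Gamma$ put $\Psi_\gamma(z)=\rho(\gamma)^{-1}\Psi(\gamma z)\rho(\gamma)$. This depends only on the coset $\Lambda\gamma$. The support of $\Psi$ is compact modulo $\Lambda$, and $\Gamma$ acts properly discontinuously. So on any compact set only finitely many cosets give a non-zero function. Define
$$\Phi(z)=\Big(\sum_{\gamma\in\Lambda\backslash\Gamma}\Psi_\gamma(z)^2\Big)^{1/2}.$$
For $g\in\Gamma$ we have $\Psi_\gamma(gz)=\rho(g)\Psi_{\gamma g}(z)\rho(g)^{-1}$, and hence $\Phi(gz)=\rho(g)\Phi(z)\rho(g)^{-1}$. The support of $\Phi$ is compact modulo $\Gamma$. By Lemma~\ref{lemSum}(2),
$$|\Phi(z)-\Phi(w)|^2\leq\sum_{\gamma\in\Lambda\backslash\Gamma}|\Psi_\gamma(z)-\Psi_\gamma(w)|^2.$$
Thus $\Phi$ is locally Lipschitz, and $|\nabla_1\Phi|^2\leq\sum_\gamma|\nabla_1\Psi_\gamma|^2$ almost everywhere. We integrate this inequality, and parts (1) and (3) of Lemma~\ref{lemSum}, over $X$. Unfolding gives
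\begin{equation}\label{eqUnfold}
\E_1(\Phi)\leq\E_1(\Psi),\qquad\|\Phi\|=\|\Psi\|,\qquad0\leq\int_X\tr\Phi\leq\int_{\Lambda\backslash\HH^d}\tr\Psi.
\end{equation}

Let $\rho$ be trivial on $\Gamma(q)$. The matrix entries of $\Phi$ are then functions on $\Gamma(q)\backslash\HH^d$. The mean value $\overline\Phi$ over this space commutes with $\rho(\Gamma)$. By Schur's lemma it is the scalar $(n|X|)^{-1}\int_X\tr\Phi$. Apply Theorem~\ref{thmBB} to each entry, sum over the entries, and divide by the degree of the covering. The result is
$$\E_1(\Phi)\geq\lambda_*\left(\|\Phi\|^2-|X|\,|\overline\Phi|^2\right)=\lambda_*\left(\|\Phi\|^2-\frac1{n|X|}\Big(\int_X\tr\Phi\Big)^2\right).$$
Combining this with \eqref{eqUnfold} proves the lemma.
\end{proof}

\subsection*{The tube around the curve}

\begin{lem}\label{lemKey}
Let $(\tau,W)$ be a representation of $\Lambda$ of degree $k$. Let $\phi$ be a test section satisfying \eqref{eqSection}, and let $u=|\phi|$. Then $\E(u)\leq\E(\phi)$, and for every $L>0$,
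\begin{equation}\label{eqKey}
2\E(\phi)-\E(u)+a_L\int_MPu^2\ \geq\ \lambda_*\left(1-\frac{kv\,b_L^{d-1}}{n}\right).
\end{equation}
\end{lem}

\begin{proof}
The first assertion follows from the triangle inequality. For the second, let $A(z)=[\phi(z)]$. Then $A(\gamma_1z)=\rho(\gamma)A(z)\rho(\gamma)^{-1}$ for $\gamma\in\Lambda$. The rank of $A(z)$ is at most $k$. By Lemma~\ref{lemAbs}, $A$ is locally Lipschitz, and almost everywhere
\begin{equation}\label{eqA}
|A|=u,\qquad\tr A\leq\sqrt k\,u,\qquad|\nabla A|^2\leq2|\nabla\phi|^2-|\nabla u|^2.
\end{equation}

Take $\eta$ from Lemma~\ref{lemRadial}, and define
$$\eta_j(z_1,z_j)=\eta\big(\dist(f_j(z_1),z_j)\big),\qquad\Psi(z_1,\dots,z_d)=A(z_1)\prod_{j=2}^d\eta_j(z_1,z_j).$$
Each $\eta_j$ is $\Lambda$-invariant, because $f_j$ is equivariant. So $\Psi$ satisfies the hypotheses of Lemma~\ref{lemPush}. If $\mathcal F$ is a fundamental domain for $\Lambda$ in $\HH$, then $\mathcal F\times\HH^{d-1}$ is one in $\HH^d$. We integrate first over each $z_j$, in polar coordinates about $f_j(z_1)$. This gives
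\begin{equation}\label{eqMass}
\|\Psi\|=1,\qquad\Big(\int_{\Lambda\backslash\HH^d}\tr\Psi\Big)^2\leq k\,b_L^{d-1}\Big(\int_Mu\Big)^2\leq k\,b_L^{d-1}|M|.
\end{equation}

It remains to compute $\E_1(\Psi)$. The integral $\int\eta_j^2\,dz_j$ does not depend on $z_1$, so
$$\int_\HH\eta_j\,\nabla_1\eta_j\,dz_j=0.$$
Expand $\nabla_1\Psi$ by the product rule. Every cross term in $|\nabla_1\Psi|^2$ contains a factor $\eta_j\nabla_1\eta_j$, and therefore integrates to zero. Next, the differential of $f_j$ is $\|f_j'\|$ times an isometry, and the distance function has unit gradient. Hence
$$\int_\HH|\nabla_1\eta_j|^2\,dz_j=\|f_j'(z_1)\|^2\int(\eta')^2\,dA\leq a_L\|f_j'(z_1)\|^2.$$
With \eqref{eqA}, we conclude that
$$\E_1(\Psi)\leq\E(A)+a_L\int_MP|A|^2\leq2\E(\phi)-\E(u)+a_L\int_MPu^2.$$
Inserting this and \eqref{eqMass} into Lemma~\ref{lemPush} gives \eqref{eqKey}.
\end{proof}

\section{Explicit bound for the spectral gap}\label{secBound}

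\subsection{The term involving $P$}

\begin{lem}\label{lemP}
Let $u\geq0$ be a compactly supported Lipschitz function on $M$ with $\|u\|=1$. Then
\begin{enumerate}
\item $\int_MPu^2\leq\kappa+(d-1)\sqrt{\E(u)/\nu}$;
\item if $d=2$, then $\int_MPu^2\leq\sqrt\kappa+\E(u)/\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u_0=|M|^{-1/2}$, and define $s\geq0$ by $s^2=1-\langle u,u_0\rangle^2$. The definition of $\nu$ gives $s^2\leq\E(u)/\nu$. Since $u^2-u_0^2$ has integral zero and $0\leq P\leq d-1$,
\begin{align*}
\int_MPu^2-\kappa&=\int_M\Big(P-\frac{d-1}2\Big)(u^2-u_0^2)\\
&\leq\frac{d-1}{2}\|u-u_0\|\,\|u+u_0\|=(d-1)s.
\end{align*}
This proves (1).

For (2), consider the map of real Hilbert spaces $T:L^2(M)\oplus\RR\to L^2(M)$ given by $T(w,t)=\sqrt P\,w+tu_0$. As $P\leq1$ and $\|\sqrt P\,u_0\|^2=\kappa$,
$$\|T(w,t)\|^2\leq\|w\|^2+t^2+2\sqrt\kappa\,|t|\,\|w\|\leq(1+\sqrt\kappa)(\|w\|^2+t^2).$$
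The adjoint has the same norm, so $\int_MPu^2+1-s^2=\|T^*u\|^2\leq1+\sqrt\kappa$.
\end{proof}

\subsection{The twisted Laplacian}

\begin{thm}\label{thmExplicit}
Let $\rho$ be an irreducible congruence representation of $\Gamma$ of degree $n$, and let $\tau$ be a representation of $\Lambda$ of degree $k$. For $L>0$ put
$$\sigma=\frac{975}{1024}-\frac{4\pi^2(d-1)}{L^2}-\frac{kv\,b_L^{d-1}}{n}.$$
\begin{enumerate}
\item If $\kappa<\sigma$, then $\lambda(\rho,\tau)\geq\nu(\sigma-\kappa)^2/d^2$.
\item If $d=2$ and $\nu=1/4$, then $\lambda(\rho,\tau)\geq(\sigma-\sqrt\kappa)/8$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\phi$ and $u$ be as in Lemma~\ref{lemKey}, and write $\lambda=\E(\phi)$. Multiply \eqref{eqKey} by $4$. Since $P\leq d-1$ and $4\lambda_*=975/1024<1$, we get
\begin{equation}\label{eqFour}
8\lambda-4\E(u)+\int_MPu^2\geq\sigma.
\end{equation}
Part (2) follows at once from Lemma~\ref{lemP}(2).

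For (1), let $g=\sigma-\kappa$, so that $0<g<1$. By \eqref{eqFour}, Lemma~\ref{lemP}(1) and $\E(u)\leq\lambda$,
$$8\lambda+(d-1)\sqrt{\lambda/\nu}\geq g.$$
Suppose that $\lambda<\nu g^2/d^2$. Then the first term is less than $2g^2/d^2\leq g/d$, and the second is less than $(d-1)g/d$. This is a contradiction.
\end{proof}

Taking $L=(\log n)/d$ gives $\sigma=975/1024-O((\log n)^{-2})$ as $n\to\infty$, with an implied constant depending only on $d$ and $kv$.

\subsection{Congruence covers}

\begin{lem}\label{lemCover}
Let $\Lambda'$ have finite index in $\Lambda$, and let $\tau$ be the permutation representation of $\Lambda$ on $W=\ell^2(\Lambda/\Lambda')$. Let $U$ be a space of $L^2$ eigenfunctions on $\Lambda'(q)\backslash\HH$ with eigenvalue $\lambda$, invariant and irreducible under $\Lambda'$. Then there is an irreducible representation $\rho$ of $\Gamma/\Gamma(q)$ whose restriction to $\Lambda'$ contains the dual $U^*$, and $\lambda(\rho,\tau)\leq\lambda$.
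\end{lem}

\begin{proof}
The group $\Lambda'/\Lambda'(q)$ is a subgroup of $\Gamma/\Gamma(q)$. By Frobenius reciprocity, $U^*$ embeds in an irreducible representation $(\rho,V)$ of the larger group. Let $\phi_0(z)\in U^*\subset V$ be evaluation at $z$. Then $\phi_0(\gamma_1z)=\rho(\gamma)\phi_0(z)$ for $\gamma\in\Lambda'$. Define $\phi(z)\in\Hom(W,V)$ on the standard basis by
$$\phi(z)\,\delta_{g\Lambda'}=\rho(g)\,\phi_0(g_1^{-1}z)\qquad(g\in\Lambda).$$
This is well defined and has the equivariance in \eqref{eqSection}. Its entries are $L^2$ eigenfunctions on a finite cover of $M$, so $\E(\phi)=\lambda\|\phi\|^2$. Multiplying $\phi$ by cutoff functions on $M$ produces test sections whose Rayleigh quotients tend to $\lambda$.
\end{proof}

\begin{thm}\label{thmMain}
Suppose that $\kappa<975/1024$. Let $\beta=\nu(975/1024-\kappa)^2/d^2$; if $d=2$ and $\nu=1/4$, one may instead let $\beta=(975/1024-\sqrt\kappa)/8$. Let $\Lambda'$ have finite index in $\Lambda$, and let $\beta'<\beta$. Then there is a $q_0$ such that, for every $q$, each $L^2$ eigenfunction on $\Lambda'(q)\backslash\HH$ with eigenvalue at most $\beta'$ is invariant under $\Lambda'(q_0)$.
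\end{thm}

\begin{proof}
Let $\tau$ be as in Lemma~\ref{lemCover}. By Theorem~\ref{thmExplicit}, there is an $n_0$ such that $\lambda(\rho,\tau)>\beta'$ for every irreducible congruence representation $\rho$ of degree greater than $n_0$. Take $q_0$ from Lemma~\ref{lemFinite}.

Now decompose an eigenspace with eigenvalue at most $\beta'$ into irreducible subspaces $U$. For each of them, the representation $\rho$ of Lemma~\ref{lemCover} has degree at most $n_0$. It is therefore trivial on $\Gamma(q_0)$, and so $\Lambda'(q_0)$ acts trivially on $U$.
\end{proof}

The next lemma contains the numerical work for \S\S\ref{secHecke}--\ref{secTeich}.

\begin{lem}\label{lemNumeric}
Let $\Gamma=\SL(2,R)$, where $R$ is a real quadratic order, and suppose that $v\leq9/(4\pi)$. Let $q$ have no prime factor below $10^6$. If $\Lambda(q)\backslash\HH$ has a new eigenvalue less than $c$, then there is a compactly supported Lipschitz function $u\geq0$ on $M$ with
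$$\|u\|=1,\qquad\E(u)<c,\qquad2c-\E(u)+0.35\int_MPu^2>0.23.$$
\end{lem}

\begin{proof}
The eigenspace contains a non-trivial irreducible subspace $U$. Apply Lemma~\ref{lemCover} with $\Lambda'=\Lambda$, so that $k=1$. The representation $\rho$ is non-trivial. Every prime factor of $q$ is at least $10^6+1$, so $n\geq5\cdot10^5$ by Lemma~\ref{lemDegree}. Choose a test section $\phi$ satisfying \eqref{eqSection} with $\E(\phi)<c$, and use Lemma~\ref{lemKey} with $L=10$. We have
$$a_{10}<0.35,\qquad b_{10}<22000,\qquad v<0.72,\qquad\lambda_*>0.238.$$
Thus $vb_{10}/n<0.032$, and the right side of \eqref{eqKey} exceeds $0.238\cdot0.968>0.23$.
\end{proof}

\section{The spectral gap for Hecke groups}\label{secHecke}

Let $m\geq5$ with $m\neq6$, and put $\xi_j=2\cos(j\pi/m)$. We take $F=\QQ(\xi_1^2)$, $\Gamma=\SL(2,\OO_F)$ and $\Lambda=\Lambda_m$. The real embeddings of $F$ are $\iota_j:\xi_1^2\mapsto\xi_j^2$, where $1\leq j<m/2$ and $(j,m)=1$. In this section the factors of $\HH^d$ are indexed by these $j$.

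\subsection{The invariants}
\textbf{The modular embedding.} We recall the construction of Cohen and Wolfart \cite{CW}. The triangle
$$T_j=\{z\in\HH\mid0\leq\operatorname{Re}z\leq1/2,\ |z|\geq1/\xi_j\}$$
has angles $0$, $\pi/2$ and $j\pi/m$. The reflections in its sides are
$$r_1(z)=-\bar z,\qquad r_2(z)=1-\bar z,\qquad r_3(z)=\frac{1}{\xi_j^2\,\bar z}.$$
For $j=1$ they are given by matrices over $F$ with totally negative determinant, and $\iota_j$ carries these to the reflections for $T_j$. The products $r_2r_1$ and $r_3r_2r_1r_3$ are the two unipotent generators of $\Lambda_m$.

Let $f_j:T_1\to T_j$ be the conformal map matching corresponding vertices. The images of $T_1$ under its reflection group tile $\HH$. Extend $f_j$ by setting $f_j(gz)=\iota_j(g)f_j(z)$ for $g$ in that group. The extension is well defined, since the stabilizer of a point of $T_1$ is generated by the reflections in the sides through it. It is holomorphic by Schwarz reflection and the removability of the vertices.

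\textbf{The constant $\kappa$.} The function $\|f_j'\|^2$ is invariant under the reflection group. Its integral over $T_1$ is the area $\pi/2-j\pi/m$ of $T_j$. Hence
\begin{equation}\label{eqKappa}
\kappa=\sum_{\substack{1<j<m/2\\(j,m)=1}}\frac{m-2j}{m-2}.
\end{equation}

\textbf{The constant $\nu$.} The orbifold $M$ is the double of a triangle, namely $T_1$ for odd $m$ and $T_1\cup r_3T_1$ for even $m$. On a compact geodesic triangle the first non-zero Neumann eigenvalue is at least $1/4$; see \cite[\S8.1]{Bu}. The corresponding Poincar\'e inequality extends to triangles with ideal vertices by exhaustion. It applies to the functions on $M$ that are even under the reflection of the double. An odd function vanishes on the boundary of the triangle. Extending it by zero to $\HH$ shows that its Rayleigh quotient is also at least $1/4$. Therefore $\nu=1/4$.

Table~\ref{tabHecke} now follows from \eqref{eqKappa} and Theorem~\ref{thmMain}. We use the second value of $\beta$ when $d=2$ and the first when $d=3$.

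\subsection{Explicit estimate for $G_5$}
Here $F=\QQ(\sqrt5)$, and $\xi_1$ is a unit of $\OO_F$. The matrix $\diag(\xi_1,1)\in\GL(2,\OO_F)$ conjugates $\Lambda_5(q)$ to $G_5(q)$ for every $q$. We have $|M|=3\pi/5$. Siegel's volume formula \cite[Chapter IV]{vdG} gives $|X|=8\pi^2\zeta_F(-1)=4\pi^2/15$. Thus $v=9/(4\pi)$.

\begin{thm}\label{thmGolden}
Let $q$ have no prime factor below $10^6$. Then the non-zero spectrum of $G_5(q)\backslash\HH$ lies in $[1/60,\infty)$.
\end{thm}

\begin{proof}
The spectrum below $1/4$ consists of eigenvalues. Since $\nu=1/4$, the non-zero ones are new. Suppose that one of them is less than $c=1/60$. Take $u$ from Lemma~\ref{lemNumeric}, and let $s=\sqrt{\E(u)}<0.13$. By Lemma~\ref{lemP}(1), $\int_MPu^2\leq1/3+2s$. Hence
$$0.23<\frac1{30}-s^2+0.35\left(\frac13+2s\right).$$
The right side increases on $[0,0.13]$ and is less than $0.225$ at $s=0.13$. This is a contradiction.
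\end{proof}

\section{The spectral gap for Teichm\"uller curves in genus two}\label{secTeich}

Let $\mathcal H$ be the space of forms of area one in $\mathcal H(2)$, with its action of $\SL(2,\RR)$. We need three known facts.

\subsection*{The curves}
By McMullen \cite{Mc1,Mc2}, each primitive Teichm\"uller curve $M$ in $\mathcal H(2)$ is a component of a Weierstrass curve $W_D$, for a non-square discriminant $D$. This curve lies on the Hilbert modular surface $X_D=\SL(\OO_D\oplus\OO_D^\vee)\backslash\HH^2$, where $\OO_D$ is the quadratic order of discriminant $D$. Each component is covered by the graph of a holomorphic map $\HH\to\HH$.

Since $\OO_D^\vee=D^{-1/2}\OO_D$, a diagonal conjugation lets us take $\Gamma=\SL(2,\OO_D)$. The Veech group is then a subgroup $\Lambda\subset\Gamma$ with a modular embedding. Its subgroup $\Lambda(q)$ is the kernel of the action on the first homology of the underlying surface with coefficients in $\ZZ/q\ZZ$.

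Bainbridge \cite{Ba} proved that $\chi(W_D)=-\frac92\chi(X_D)$. We have $|W_D|=2\pi|\chi(W_D)|$ and $|X_D|=4\pi^2\chi(X_D)$. Consequently, for all $D$,
\begin{equation}\label{eqVol}
v\leq\frac9{4\pi}.
\end{equation}

\subsection*{The Lyapunov exponent}
For $\omega\in\mathcal H$, consider the bilinear form
$$(\alpha_1,\alpha_2)\mapsto\frac i2\int\alpha_1\alpha_2\,\frac{\bar\omega}{\omega}$$
on holomorphic one-forms. With respect to the Hodge norm, its singular values are $1$ and a number in $[0,1]$. Let $\widetilde P(\omega)$ be the square of the latter; it is continuous on $\mathcal H$. By the Ahlfors--Rauch formula, the form is the derivative of the period matrix along the Teichm\"uller disc. Hence $\widetilde P=P$ on each of our curves.

The Kontsevich--Forni formula \cite{Fo,FMZ} states that the integral of $\widetilde P$ against an ergodic $\SL(2,\RR)$-invariant probability measure is the second Lyapunov exponent of that measure. On $\mathcal H$ this exponent is always $1/3$, by \cite{Ba}. Ergodic decomposition now gives
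\begin{equation}\label{eqThird}
\int_{\mathcal H}\widetilde P\,d\mu=\frac13
\end{equation}
for every $\SL(2,\RR)$-invariant probability measure $\mu$ on $\mathcal H$.

\subsection*{Recurrence}
Let $\theta_t$ be the bi-$\SO(2)$-invariant probability measure on the double coset of $\diag(e^t,e^{-t})$. It is invariant under $g\mapsto g^{-1}$. There are an $\SO(2)$-invariant function $Y:\mathcal H\to[1,\infty)$ with relatively compact sublevel sets, and positive constants $t,C_0,C_1$, such that for all $x\in\mathcal H$,
\begin{equation}\label{eqDrift}
\int Y(gx)\,d\theta_t(g)\leq e^{-2}Y(x)+C_0,\qquad\sup_{g\in\operatorname{supp}\theta_t}\left|\log\frac{Y(gx)}{Y(x)}\right|\leq C_1.
\end{equation}
This is due to Eskin and Masur and to Athreya; see \cite{At}, or \cite[Proposition 2.13]{EMM} with the empty submanifold.

\medskip
The following lemma replaces Lemma~\ref{lemP}. It does not involve $\nu$.

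\begin{lem}\label{lemUniform}
There is an absolute $\epsilon_0>0$ with the following property. Let $M$ be a primitive Teichm\"uller curve in $\mathcal H(2)$. Let $u\geq0$ be a compactly supported Lipschitz function on $M$ with $\|u\|=1$ and $\E(u)<\epsilon_0$. Then $\int_MPu^2\leq1/2$.
\end{lem}

\begin{proof}
Suppose not. Then there are curves $M_i$ and functions $u_i$ with $\E(u_i)\to0$ and $\int_{M_i}Pu_i^2>1/2$. Lift $u_i$ to the closed $\SL(2,\RR)$-orbit in $\mathcal H$ over $M_i$. Give this orbit the invariant measure $m_i$ that projects to the area measure. Integrating $\nabla u_i$ along geodesic segments shows that
\begin{equation}\label{eqAlmost}
\|u_i\circ g-u_i\|\to0,
\end{equation}
uniformly for $g$ in compact subsets of $\SL(2,\RR)$.

We first show that the probability measures $\mu_i=u_i^2m_i$ are tight. Let $y=\log Y$. By \eqref{eqDrift} and Jensen's inequality, there is a $y_0$ such that
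$$\int\big(y(x)-y(gx)\big)\,d\theta_t(g)\geq1\qquad\text{whenever }y(x)\geq y_0.$$
For $K>0$, let $\psi:\RR\to[0,1]$ be $0$ up to $y_0$, be $1$ from $y_0+K$ on, and be linear in between. Put $h=\psi(y)u_i$. The substitution $(x,g)\mapsto(gx,g^{-1})$ preserves $m_i\times\theta_t$, and so
$$\iint\big(y(x)-y(gx)\big)\,h(x)h(gx)\,d\theta_t\,dm_i=0.$$
Since $h$ vanishes where $y\leq y_0$, it follows that
\begin{align*}
\|h\|^2&\leq\iint\big(y(x)-y(gx)\big)\,h(x)\big(h(x)-h(gx)\big)\,d\theta_t\,dm_i\\
&\leq C_1\|h\|\sup_{g\in\operatorname{supp}\theta_t}\|h-h\circ g\|.
\end{align*}
For these $g$ we have $\|h-h\circ g\|\leq\|u_i-u_i\circ g\|+C_1/K$. Therefore, by \eqref{eqAlmost},
$$\limsup_{i\to\infty}\ \mu_i\{y\geq y_0+K\}\leq C_1^4/K^2.$$
As $K$ is arbitrary, the sequence is tight.

A subsequence of $\mu_i$ thus converges weakly to a probability measure $\mu$. It is $\SL(2,\RR)$-invariant by \eqref{eqAlmost}. The function $\widetilde P$ is bounded and continuous, so $\int\widetilde P\,d\mu\geq1/2$. This contradicts \eqref{eqThird}.
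\end{proof}

\begin{thm}\label{thmTeich}
Let $c=\min(\epsilon_0,1/60)$. Let $\Lambda\backslash\HH$ be a primitive Teichm\"uller curve in $\mathcal H(2)$, and let $q$ have no prime factor below $10^6$. Then every new eigenvalue of $\Lambda(q)\backslash\HH$ is at least $c$.
\end{thm}

\begin{proof}
Suppose that there is a new eigenvalue less than $c$. By \eqref{eqVol}, Lemma~\ref{lemNumeric} applies. The function $u$ that it provides has $\E(u)<\epsilon_0$. Lemma~\ref{lemUniform} then gives
$$0.23<\frac1{30}+\frac{0.35}{2}<0.21,$$
which is impossible.
\end{proof}

\begin{thebibliography}{EMM}

\bibitem[AY]{AY} H. Araki and S. Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. \textbf{81} (1981), 89--96.

\bibitem[At]{At} J. S. Athreya, \emph{Quantitative recurrence and large deviations for Teichm\"uller geodesic flow}, Geom. Dedicata \textbf{119} (2006), 121--140.

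\bibitem[Ba]{Ba} M. Bainbridge, \emph{Euler characteristics of Teichm\"uller curves in genus two}, Geom. Topol. \textbf{11} (2007), 1887--2073.

\bibitem[Be]{Be} M. E. B. Bekka, \emph{Amenable unitary representations of locally compact groups}, Invent. Math. \textbf{100} (1990), 383--401.

\bibitem[BB]{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. (2) \textbf{174} (2011), 581--605.

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\mathbb F_p)$}, Ann. of Math. (2) \textbf{167} (2008), 625--642.

\bibitem[Br1]{Br1} R. Brooks, \emph{The bottom of the spectrum of a Riemannian covering}, J. Reine Angew. Math. \textbf{357} (1985), 101--114.

\bibitem[Br2]{Br2} R. Brooks, \emph{The spectral geometry of a tower of coverings}, J. Differential Geom. \textbf{23} (1986), 97--107.

\bibitem[Bu]{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Progress in Mathematics 106, Birkh\"auser, 1992.

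\bibitem[CM]{CM} I. Calder\'on and M. Magee, \emph{Explicit spectral gap for Schottky subgroups of $\SL(2,\ZZ)$}, arXiv:2303.17950.

\bibitem[CW]{CW} P. Cohen and J. Wolfart, \emph{Modular embeddings for some non-arithmetic Fuchsian groups}, Acta Arith. \textbf{56} (1990), 93--110.

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\RR)$ action on moduli space}, Ann. of Math. (2) \textbf{182} (2015), 673--721.

\bibitem[Fo]{Fo} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. (2) \textbf{155} (2002), 1--103.

\bibitem[FMZ]{FMZ} G. Forni, C. Matheus and A. Zorich, \emph{Lyapunov spectrum of invariant subbundles of the Hodge bundle}, Ergodic Theory Dynam. Systems \textbf{34} (2014), 353--408.

\bibitem[Ga]{Ga} A. Gamburd, \emph{On the spectral gap for infinite index ``congruence'' subgroups of $\SL_2(\ZZ)$}, Israel J. Math. \textbf{127} (2002), 157--200.

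\bibitem[vdG]{vdG} G. van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.

\bibitem[HS]{HS} W. He and N. de Saxc\'e, \emph{Trou spectral dans les groupes simples}, preprint, 2021.

\bibitem[KS]{KS} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, Appendix 2 to H. Kim, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

\bibitem[Ko]{Ko} E. Kowalski, \emph{Explicit growth and expansion for $\SL_2$}, arXiv:1201.1139.

\bibitem[Li]{Li} E. H. Lieb, \emph{Convex trace functions and the Wigner--Yanase--Dyson conjecture}, Adv. Math. \textbf{11} (1973), 267--288.

\bibitem[Ma1]{Ma1} M. Magee, \emph{Quantitative spectral gap for thin groups of hyperbolic isometries}, J. Eur. Math. Soc. \textbf{17} (2015), 151--187.

\bibitem[Ma2]{Ma2} M. Magee, \emph{On Selberg's eigenvalue conjecture for moduli spaces of abelian differentials}, Compos. Math. \textbf{155} (2019), 2354--2398.

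\bibitem[Mar]{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mc1]{Mc1} C. T. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003), 857--885.

\bibitem[Mc2]{Mc2} C. T. McMullen, \emph{Teichm\"uller curves in genus two: discriminant and spin}, Math. Ann. \textbf{333} (2005), 87--130.

\bibitem[M\"o]{Mo} M. M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006), 327--344.

\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem[Se]{Se} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8}, Amer. Math. Soc., 1965, 1--15.

\bibitem[Sh]{Sh} Y. Shalom, \emph{Expanding graphs and invariant means}, Combinatorica \textbf{17} (1997), 555--575.

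\bibitem[So]{So} L. Soares, \emph{Explicit spectral gap for Hecke congruence covers of arithmetic Schottky surfaces}, arXiv:2305.02228.

\bibitem[Va]{Va} P. P. Varj\'u, \emph{Expansion in $\SL_d(\OO_K/I)$, $I$ square-free}, J. Eur. Math. Soc. \textbf{14} (2012), 273--305.

\end{thebibliography}

\end{document}
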